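\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cO}{\mathcal O}
\newcommand{\Hom}{\mathrm{Hom}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Stable objects on Fano manifolds of higher Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the simple modules over any finitely presented ring classify the slope stable sheaves along a segment of normalized Chern characters on a suitable Fano manifold. The same holds on a blow-up along curves of any Fano threefold of Picard number one, and for a geometric Bridgeland stability condition on a product of del Pezzo surfaces. The points of the segment which carry stable objects can form any recursively enumerable set. In particular, no algorithmic criterion of Dr\'ezet--Le Potier type exists on these varieties.

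\medskip\noindent\textbf{Keywords.} stability condition, Fano manifolds, Bogomolov--Gieseker type inequality, universality
\end{abstract}

\section*{Introduction}
The \emph{existence problem} asks which numerical classes on a projective variety are represented by stable objects. Dr\'ezet and Le Potier \cite{DLP} solved it on $\mathbf P^2$, and answers are known on further surfaces, see for example \cite{Yo,CH}. It is closely tied to Bridgeland's stability conditions \cite{Br}: bounds for Chern characters describe the geometric chamber of a surface \cite{FLZ} and drive the construction on threefolds \cite{BMT,BMS}.

On Fano threefolds of Picard number one, Li \cite{Li1} proved the conjecture of Bayer, Macr\`{\i} and Toda, together with a strengthening of the Bogomolov inequality. Finer bounds on $\mathbf P^3$ are due to Koseki \cite{Ko} and Schmidt \cite{Sch}. By now stability conditions are known to exist on all smooth projective varieties \cite{Li2}, and a corrected inequality for $\ch_3$ holds in every dimension \cite{LLPZ}. These results leave open which classes are stable. In this paper we show that the answer can be arbitrarily complicated on Fano manifolds and on rational threefolds.

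\medskip
\textbf{Notations}: We work over $\mathbb C$. For a torsion-free sheaf $E$ of rank $r$ on a smooth projective variety $X$, put
\[v(E):=\left(\frac{\ch_1(E)}r,\frac{\ch_2(E)}r\right)\in N^1(X)_{\mathbb Q}\oplus N^2(X)_{\mathbb Q}.\]
A sheaf is \emph{$H$-stable} if it is torsion-free and slope stable for the ample divisor $H$. Let $R=\mathbb Z\langle x_1,\dots,x_m\rangle/(f_1,\dots,f_l)$ be a finitely presented ring with an idempotent $e$. A \emph{module} is a finite-dimensional complex representation $M$ of $R$, and we write $t(M):=\dim eM/\dim M$. All bijections below are between isomorphism classes.

\begin{theorem}\label{main}
For every $(R,e)$ there are a smooth projective variety $X$, an ample divisor $H$, a positive integer $N$ and an injective affine map $t\mapsto v_t$ such that, for each rational $t\in[0,1]$, there is a bijection $M\mapsto E_M$ between
\begin{itemize}
\item simple modules with $t(M)=t$, and
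\item reflexive hulls of $H$-stable sheaves $E$ with $v(E)=v_t$.
\end{itemize}
The rank of $E_M$ is $N\dim M$. One may choose $X$ in either of the following ways.
\begin{itemize}
\item[(a)] $X$ is an iterated blow-up, along smooth curves, of any given smooth Fano threefold of Picard number one. Then $E_M$ is locally free and $v(E_M)=v_t$.
\item[(b)] $X$ is a Fano manifold, namely the blow-up of some $\mathbf P^{2s}$ along $s$ transversal linear subspaces of codimension two.
\end{itemize}
\end{theorem}

For instance, take a group ring and $e=1$. Then the irreducible representations of any finitely presented group are exactly the stable bundles with one value of $v$ on a rational threefold.

\begin{cor}\label{re}
Let $T\subset\mathbb Q\cap(0,1)$ be recursively enumerable. In both cases (a) and (b) there are $X$, $H$ and $v_t$ with
\[T=\{t\in\mathbb Q\cap(0,1)\mid v_t=v(E)\text{ for some $H$-stable sheaf }E\}.\]
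For suitable fixed $(X,H)$, no algorithm decides whether a given $v_t$ is realized, and no computable function of $t\in T$ bounds the least rank of a stable sheaf realizing it.
\end{cor}

\textbf{The idea of the proof:} We pass through configurations of subspaces $K_i$ of a vector space $V$ with prescribed inclusions. Such a configuration gives a Hecke modification of $V\otimes\cO$ along the exceptional divisors of a blow-up $X\to Y$. The main geometric point is that \emph{every} stable sheaf with these invariants arises in this way, for one polarization and all ranks simultaneously. For this we weigh the Harder--Narasimhan factors of the direct image on $Y$ against the contribution of the exceptional divisors to $\ch_2$. Stability rules out factors of large slope, and the strengthened Bogomolov inequality rules out those of small non-zero slope.

Inclusions are closed conditions, whereas the relations of a ring can only be encoded once certain maps are known to be invertible. We force invertibility by inserting vertices of weight zero in a quiver: a degenerate map then makes the object at best strictly semistable. The same encoding applies to Bridgeland stability.

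\begin{theorem}\label{bri}
For every $(R,e)$ there are a power $X$ of the Hirzebruch surface $\mathbf F_1$, a geometric stability condition $\sigma$ on $X$ and an affine map $t\mapsto u_t\in K(X)_{\mathbb Q}$ with the following property. The $\sigma$-stable objects of the heart with class in $\mathbb Q_{>0}u_t$ are in bijection with the simple modules with $t(M)=t$.
\end{theorem}

The closest earlier work is of two kinds. Payne \cite{Pa} used Klyachko's filtrations \cite{Kl} to prove Murphy's law, in the sense of Vakil \cite{Va}, for toric bundles with fixed equivariant Chern class. K\"uhne and Yashfe \cite{KY} showed that representability of matroids by subspace arrangements is undecidable. Our Lemma \ref{quiver} uses the non-commutative von Staudt construction, as in \cite{KY,KPY}, and is related to \cite{NRS}. Diophantine equations were encoded in finitely presented algebras by Anick \cite{An}.

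\medskip
\textbf{Organization:} Section \ref{s1} contains the inequality needed on $Y$ and the language of configurations. Section \ref{s2} turns modules into configurations, and Section \ref{s3} turns configurations into sheaves. In Section \ref{s4} we construct the varieties and prove the results above.

\medskip
\textbf{Other cases:} Our varieties have large Picard number, and the method says nothing about the existence problem in Picard number one. It relies on strict stability, so it does not settle the problem for semistable sheaves or the computability of the Le Potier function. The undecidability concerns all ranks at once, not a single Chern character.

\section{Sheaves of small slope and configurations of subspaces}\label{s1}

\subsection{A strict Bogomolov type inequality}
Throughout the paper, $Y$ is either $\mathbf P^n$ with $n\geq3$ or a smooth Fano threefold of Picard number one. Let $n=\dim Y$ and let $A$ be the ample generator of $\mathrm{Pic}(Y)$. For $F$ torsion-free of rank $r$, define $\mu(F)$ by $c_1(F)=r\mu(F)A$. If $F$ is semistable, the Bogomolov inequality reads
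\begin{equation}\label{bog}
A^{n-2}\ch_2(F)\leq \tfrac12A^n\,r\mu(F)^2 .
\end{equation}

\begin{lemma}\label{cusp}
There is $\mu_0>0$ such that, for every semistable torsion-free sheaf $F$ on $Y$:
\begin{itemize}
\item[(1)] if $0<|\mu(F)|<\mu_0$, then $A^{n-2}\ch_2(F)<0$;
\item[(2)] if $\mu(F)=0$ and $A^{n-2}\ch_2(F)\geq0$, then $F^{\vee\vee}$ is a trivial bundle.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $Y$ be a Fano threefold of index $\iota$ and degree $d$. Consider the region of points $(x,y)$ with
\[x^2-2y<\frac3{2\iota d}\quad\text{and}\quad y>kx-\frac{k^2}2\ \text{ for all }k\in\mathbb Z.\]
By \cite[Proposition 3.2]{Li1}, the point $(\mu,A\,\ch_2/(dr))$ of a tilt-stable object of rank $r\geq3$ is not in the closure of this region. This applies to slope stable sheaves \cite[Lemma 2.7]{BMS}. The closure contains all $(x,y)$ with $|x|$ small and $y\geq0$. If $0<|\mu(F)|<\frac12$, the stable factors of $F$ have rank at least $3$, and the claim follows.

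On $\mathbf P^n$ the claim is a case of \cite[Theorem 1.2]{Ko}; here is a direct argument. We show by induction on $n\geq2$ that
\[\ch_2(F)/r\leq\alpha_n\mu^2-\beta_n|\mu|\qquad\text{for some }\alpha_n,\beta_n>0.\]
On $\mathbf P^2$, if $|\mu|<1$, then semistability and Serre duality give $\chi(F(-1))\leq0$ and $\chi(F(-2))\leq0$, that is, $\ch_2/r\leq-|\mu|/2$. With \eqref{bog} for $|\mu|\geq1$, we may take $\alpha_2=1$ and $\beta_2=\frac12$.

For $n\geq3$, let $r_i,\mu_i$ be the ranks and slopes of the Harder--Narasimhan factors of $F$ on a general hyperplane. By \cite[Theorem 3.1]{La},
\[\sum r_i(\mu_i-\mu)^2\leq r\mu^2-2\ch_2(F).\]
Adding the inequalities for the factors gives
\[\ch_2(F)\leq\alpha_{n-1}\bigl(2r\mu^2-2\ch_2(F)\bigr)-\beta_{n-1}r|\mu|,\]
which completes the induction.

(2) By \eqref{bog}, $A^{n-2}\ch_2(F^{\vee\vee})=0$. By \cite[Theorem 2]{Si}, $F^{\vee\vee}$ is an iterated extension of stable bundles with vanishing Chern classes, and these are unitary flat. Since $Y$ is simply connected and $\mathrm H^1(\cO_Y)=0$, it is trivial.
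\end{proof}

\subsection{Configurations}
A \emph{pattern} is a finite set $I$ with arrows $i\to j$ between distinct elements, at most one for each pair. The two ends of an arrow are \emph{joined}. A \emph{configuration} is a finite-dimensional space $V\neq0$ with subspaces $K_i$, $i\in I$, such that $K_i\subset K_j$ whenever $i\to j$. Its \emph{type} is $k=(\dim K_i/\dim V)_{i\in I}$. Given positive weights $h=(h_i)$, it is \emph{$h$-stable} if
\[\frac{\sum h_i\dim(W\cap K_i)}{\dim W}<\sum h_ik_i\qquad\text{for all }0\neq W\subsetneq V.\]

\begin{theorem}\label{conf}
For every $(R,e)$ there are a pattern, positive integers $h_i,\Lambda,N$, and a non-constant affine map $t\mapsto k(t)$ with $\sum h_ik_i(t)=\Lambda$, such that the $h$-stable configurations $V$ of type $k(t)$ are in bijection with the simple modules $M$ with $t(M)=t$. Moreover $\dim V=N\dim M$.
\end{theorem}

\section{From modules to configurations}\label{s2}
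Our quivers are finite and acyclic, without multiple arrows. A \emph{relation} is a pair $(a,b)$ of distinct vertices; it requires the sum of all paths from $a$ to $b$ to vanish. Let $\theta$ be an integral linear form on dimension vectors. Following King \cite{Ki}, up to sign, a non-zero representation is \emph{$\theta$-stable} if $\theta$ vanishes on it and is negative on its non-zero proper subrepresentations.

\begin{lemma}\label{quiver}
For every $(R,e)$ there are a quiver with relations, a form $\theta$, and a non-constant affine family of vectors $d(t)$, with $\theta(d(t))=0$ and constant sum of entries, such that the following holds. The $\theta$-stable representations of dimension $\nu d(t)$ are in bijection with the simple modules $M$ with $\dim M=\nu$ and $t(M)=t$.
\end{lemma}

\begin{proof}
Add generators for intermediate expressions and for copies of generators. Then $R$ is generated by $x_0=1$, $x_1=e$, $x_2=1-e$, $x_3,\dots,x_m$, subject to equations
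\[x_i=x_j,\qquad x_k=x_i+x_j,\qquad x_k=x_ix_j .\]
The indices in each equation are distinct, and they are non-zero in the last kind.

Start with vertices $0,\dots,m$. A \emph{point} is a further vertex with an arrow to each element of a subset of $\{0,\dots,m\}$, called its support. A \emph{line} is a further vertex with an arrow from each element of its support. A point $q$ \emph{lies on} a line $\ell$ if we impose the relation $(q,\ell)$, which reads $\sum_i\ell_iq_i=0$. Some arrows will be marked. We introduce the following vertices.
\begin{itemize}
\item A point $u$ with full support and all arrows marked, and a point $p$ with full support, marked at $0$.
\item For each pair $i<j$, a line $\ell^{ij}=\ell^{ji}$ and a point $u^{ij}=u^{ji}$, both with support $\{i,j\}$ and marked at $i$. The points $u$ and $u^{ij}$ lie on $\ell^{ij}$. If $x_i=x_j$ is an equation, then so does $p$.
\item For each equation $x_k=x_i+x_j$, a line with support $\{i,j,k\}$, marked at $k$, through $u^{ik}$, $u^{jk}$ and $p$.
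\item For each equation $x_k=x_ix_j$, three vertices: a line $\ell$ through $p$ with support $\{0,i\}$, marked at $i$; a point $q$ on $\ell$, $\ell^{0j}$ and $\ell^{ik}$ with support $\{0,i,j,k\}$, marked at $0$; and a line $\ell'$ through $q$ and $p$ with support $\{j,k\}$, marked at $k$.
\end{itemize}

The marked arrows form a spanning tree. Suppose they act by isomorphisms, and use them to identify all spaces with one space $M$. Write $p=(1,X_1,\dots,X_m)$, and regard lines as equations in $z_0,\dots,z_m$. Then $\ell^{ij}$ is $z_i=z_j$, and $u^{ij}=(1,1)$. The line of a sum is therefore $z_k=z_i+z_j$. For a product, $\ell$ is $z_i=X_iz_0$, so $(q_0,q_i,q_j,q_k)=(1,X_i,1,X_i)$, and $\ell'$ is $z_k=X_iz_j$. Thus all maps are determined by the $X_i$, and the remaining incidences of $p$ are exactly the equations of $R$.

Now subdivide each marked arrow, and the arrows $p\to1$ and $p\to2$, by a new vertex. Let $d(t)$ be $t$ and $1-t$ at the last two new vertices, and $1$ elsewhere. Put
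\[\theta(w):=\sum_{a\to b\text{ marked}}(w_a-w_b),\]
where the sum runs over the arrows before subdivision. The new vertices have weight zero.

Consider a $\theta$-stable representation of dimension $\nu d(t)$ and a new vertex $z$. The kernel of the outgoing map at $z$ is a proper subrepresentation with $\theta=0$, so it is zero. Replacing the space at $z$ by the image of the incoming map gives a non-zero subrepresentation with $\theta=0$, so that map is onto. Hence the marked arrows are isomorphisms, and the two remaining new spaces are $eM$ and $(1-e)M$. So the representation comes from a module $M$ with $t(M)=t$.

Conversely, take the representation of a module $M$. Every subrepresentation has $\theta\leq0$, with equality exactly when it is one and the same submodule $W$ at all old vertices. If $W$ is $0$ or $M$, the subrepresentation is zero or everything. Since every submodule occurs, the representation is stable if and only if $M$ is simple.
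\end{proof}

\begin{proof}[Proof of Theorem \ref{conf}]
Number the vertices in Lemma \ref{quiver} by $1,\dots,s$ so that arrows increase the index. The pattern has four elements $U_a,\Gamma_a,C_a,\Delta_a$ for each vertex. For $a\neq b$ we impose
\begin{gather*}
U_a\subset C_b,\qquad \Gamma_a\subset\Delta_b,\\
\Gamma_a\subset C_b\ \text{ if $b<a$ or $(a,b)$ is a relation},\qquad
U_a\subset\Delta_b\ \text{ if there is no arrow $a\to b$}.
\end{gather*}
For $d=\nu d(t)$, we require that $\dim V=\sum d_a$, that $U_a,\Gamma_a$ have dimension $d_a$, and that $C_a,\Delta_a$ have codimension $d_a$. This defines $k(t)$ and $N$.

A representation $(M_a)$ gives a configuration as follows. Let $V=\bigoplus M_a$, let $\varphi\in\mathrm{End}(V)$ be the sum of the arrows, and put $g=(1-\varphi)^{-1}$. Set
\begin{equation}\label{std}
U_a=M_a,\qquad C_a=\bigoplus_{b\neq a}M_b,\qquad\Gamma_a=gU_a,\qquad\Delta_a=gC_a.
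\end{equation}
Here $U_a\subset\Delta_b$ means $\varphi_{ba}=0$. Also $\Gamma_a\subset C_b$ means $g_{ba}=0$, and $g_{ba}$ is the sum of all paths from $a$ to $b$.

Give $C_a$ and $\Delta_a$ weight $1$, give $\Gamma_a$ weight $\gamma_a$, and give $U_a$ weight $\Lambda+\lambda_a$, where $\lambda_a:=\theta_a-\gamma_a-2s+2$. Let $P$ be the dimension of the path algebra. Choose the integers $\gamma_s,\dots,\gamma_1,\Lambda$, in this order, so that
\[\gamma_a>P\max_b|\theta_b|+\sum_{b>a}|\lambda_b|,\qquad\Lambda>2s+\sum_a(\gamma_a+|\lambda_a|).\]
Put $\epsilon(W):=\sum h_i\dim(W\cap K_i)-\Lambda\dim W$. Then $\epsilon(V)=\theta(d)=0$, so stability means that $\epsilon<0$ on non-zero proper subspaces. In the situation \eqref{std}, $\epsilon(W)=\theta(W)$ for every subrepresentation $W$.

\emph{A stable configuration comes from a stable representation.} Suppose that non-zero vectors taken from $l$ different spaces $U_a$ add up to zero. Their span $W$ has dimension at most $l-1$, so $\epsilon(W)\geq\Lambda-\sum|\lambda_a|>0$, a contradiction. Hence $V=\bigoplus U_a$. It follows that $C_a=\bigoplus_{b\neq a}U_b$ and $\Gamma_a\subset\bigoplus_{b\geq a}U_b$.

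If a non-zero vector of $\Gamma_a$ had no component in $U_a$, the span $W$ of its components would have $\epsilon(W)\geq\gamma_a-\sum_{b>a}|\lambda_b|>0$. So $\Gamma_a=gU_a$ for a unique block unitriangular $g$, and then $\Delta_a=gC_a$. The remaining inclusions say that $\varphi=1-g^{-1}$ is a representation satisfying the relations. It is stable because $\epsilon=\theta$ on subrepresentations.

\emph{A stable representation gives a stable configuration.} Let $W\subset V$. Put $W_a=W\cap U_a$, $W'=\bigoplus W_a$ and $x=\dim W/W'$. The choice of $\Lambda$ gives $\epsilon(W)\leq\epsilon(W')-x$.

Let $y_a$ be the rank of $g:W_a\to V/W'$, and let $y=\sum y_a$. Then $\dim(W'\cap\Gamma_a)=\dim W_a-y_a$. Both $C_a$ and $\Delta_a$ meet $W_a$ trivially, so
\[\epsilon(W')\leq\theta(W')-\sum\gamma_ay_a.\]
There is a subspace $S$ of dimension at most $y$ with $gW'\subset W'+S$. The sum of $W'$ and the subrepresentation generated by $S$ is graded and $g$-invariant. It is therefore a subrepresentation $W''$, and $\dim W''/W'\leq Py$. Altogether
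\[\epsilon(W)\leq\theta(W'')-x-y\leq0.\]
Equality forces $W=W''$ and $\theta(W)=0$, hence $W=0$ or $W=V$.

Finally, the configuration determines the grading and $g$, so the two notions of isomorphism agree.
\end{proof}

\begin{lemma}\label{dioph}
Let $T\subset\mathbb Q\cap(0,1)$ be recursively enumerable. There is a pair $(R,e)$ such that $T$ is the set of values in $(0,1)$ of $t(M)$ on simple modules.
\end{lemma}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, there is an integer polynomial $f(\nu_0,\dots,\nu_l)$ with the following property. Given integers $\nu_0,\nu_1$, the equation $f=0$ is solvable in integers $\nu_2,\dots,\nu_l$ if and only if $0<\nu_1<\nu_0$ and $\nu_1/\nu_0\in T$. After replacing each unknown by a difference of two, solvability is equivalent to solvability in non-zero integers.

Let $R$ be generated by central elements $\nu_j$, mutually commuting $\mathfrak{sl}_2$-triples $(\xi_j^+,\xi_j,\xi_j^-)$ for $0\leq j\leq l$, and an idempotent $e$ commuting with all generators except $\xi_0^\pm$. We impose
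\begin{gather*}
f(\nu)=0,\qquad(\xi_j+1)^2+4\xi_j^-\xi_j^+=\nu_j^2,\\
e\,\xi_0^-(1-e)=0,\qquad(\xi_0-\nu_0+2\nu_1+1)[e,\xi_0^-]=0.
\end{gather*}

On a simple module $M$ the $\nu_j$ are scalars. By the Casimir relations they are non-zero integers, and $M=L\otimes M'$, where $L$ is the tensor product of the irreducible representations of dimensions $|\nu_j|$. In particular $\nu_1/\nu_0\in T$.

On the $\xi_0$-weight space of weight $\nu_0+1-2i$, the element $e$ acts by an idempotent $e_i\in\mathrm{End}(M')$. The last relation says that $e_i=e_{i+1}$ unless $i=\nu_1$. Write $e'$ for the value at $i\leq\nu_1$ and $e''$ for the other value. Then $e''(1-e')=0$, so $\ker e'$ is invariant under both. By simplicity $\dim M'=1$ and $(e',e'')$ is $(0,0)$, $(1,1)$ or $(1,0)$. Hence $t(M)$ is $0$, $1$ or $\nu_1/\nu_0$. Conversely, a solution of $f=0$ in non-zero integers and the choice $(1,0)$ give a simple module with $t(M)=\nu_1/\nu_0$.
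\end{proof}

\section{From configurations to sheaves}\label{s3}

\begin{defn}\label{model}
A \emph{model} of a pattern $I$ is the successive blow-up $\pi:X\to Y$ of distinct smooth irreducible subvarieties $Z_i$, $i\in I$, of codimension two, with smooth strict transforms, such that:
\begin{itemize}
\item the exceptional prime divisors $D_i$ have simple normal crossings, and each $D_i\cap D_j$ is empty or irreducible, and non-empty if $i,j$ are joined;
\item some class $\Omega\in N^{n-2}(X)$ vanishes on $D_i\cap D_j$ for all unjoined pairs $i\neq j$, and is positive on every other subvariety of codimension two.
\end{itemize}
\end{defn}

Fix a model. We write $A$ also for $\pi^*A$, and put $d_i=A^{n-2}Z_i$. A configuration $V$ defines the reflexive sheaf
\[E(V):=\ker\Bigl(V\otimes\cO_X\to\bigoplus_i(V/K_i)\otimes\cO_{D_i}\Bigr).\]
For $k\in(\mathbb Q\cap[0,1])^I$, put $q_i=1-k_i$ and
\[v(k):=\Bigl(-\sum q_iD_i,\ \ \frac12\sum q_iD_i^2+\sum_{i\to j}q_jD_iD_j\Bigr).\]
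For an ample divisor $H$, put $w_i:=H^{n-1}D_i/H^{n-1}A>0$ and $\eta:=\sum w_i$.

\begin{prop}\label{sheaves}
Suppose $\eta$ is smaller than a constant depending only on $Y$. Then $V\mapsto E(V)$ is a bijection from $w$-stable configurations of type $k$ to reflexive hulls of $H$-stable sheaves $E$ with $v(E)=v(k)$.
\end{prop}

We first compare the two notions of stability. We then show that a semistable sheaf with invariants $v(k)$ is trivial in codimension one on $Y$, and that its modifications along the $D_i$ are constant.

\begin{lemma}\label{stab}
For small $\eta$, the sheaf $E(V)$ is $H$-stable if and only if $V$ is $w$-stable.
\end{lemma}

\begin{proof}
We normalize degrees by $H^{n-1}A$. For $W\subset V$, put $\rho_i=\dim W/(W\cap K_i)$. The subsheaf $E(V)\cap(W\otimes\cO_X)$ has degree $-\sum w_i\rho_i$. It remains to show that each subsheaf $E'$ of rank $r'$ has degree at most $-\sum w_i\rho_i$ for some $W$ of dimension $r'$.

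Write $c_1(E')=-cA-\sum b_iD_i$; here $c\geq0$. Let $W\subset V$ be the fibre of $E'$ at a general point. Fix $i$, and choose $r'$ linear forms on $V$ which are independent on $W$, such that $\rho_i$ of them vanish on $K_i$. Their wedge product is a non-zero map $\det E'\to\cO(-\rho_iD_i)$. Its divisor pushes forward to a member of $|cA|$ with multiplicity at least $\rho_i-b_i$ along $Z_i$.

Multiplicities of members of $|cA|$ are at most $Cc$, where $C$ depends only on $Y$. So if $C\eta\leq1$, then
\[\deg E'=-c-\sum w_ib_i\leq-c(1-C\eta)-\sum w_i\rho_i\leq-\sum w_i\rho_i.\qedhere\]
\end{proof}

For a torsion-free sheaf $G$ on $X$, write $F(G):=(\pi_*G)^{\vee\vee}$. Define
\[\psi(a):=\max_{m\in\mathbb Z}\Bigl(ma-\frac{m(m+1)}2\Bigr).\]
Taking $m=0$ and $m=\lfloor a\rfloor$ shows that $\psi(a)\geq0$ and $\psi(a)\geq a(a-1)/2$.

\begin{lemma}\label{local}
If $G$ has rank $r$ and $c_1(G)=r(\mu A-\sum a_iD_i)$, then
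\[A^{n-2}\ch_2(G)\leq A^{n-2}\ch_2(F(G))-r\sum d_i\Bigl(\frac{a_i}2+\psi(a_i)\Bigr).\]
\end{lemma}

\begin{proof}
Let $\Pi\subset Y$ be a general complete intersection surface for a very ample multiple of $A$. Its preimage $S$ is the blow-up of $\Pi$ at the points of $\Pi\cap\bigcup Z_i$. The sheaf $F(G)|_\Pi$ is locally free and contains $\pi_*(G|_S)$ with finite colength. Since $R^1\pi_*(G|_S)$ has finite length, $\chi(G|_S)\leq\chi(F(G)|_\Pi)$. By Riemann--Roch,
\[A^{n-2}\ch_2(G)\leq A^{n-2}\ch_2(F(G))+\frac r2\sum d_ia_i.\]
Apply this to $G(\sum(m_i+1)D_i)$, which has the same $F(G)$. The result is the stated inequality with $m_ia_i-m_i(m_i+1)/2$ in place of $\psi(a_i)$.
\end{proof}

Suppose now that $v(E)=v(k)$. Consider a filtration of $E$ with torsion-free factors $G_j$ of rank $r_j$, and write
\[c_1(G_j)=r_j\Bigl(\mu_jA-\sum_ia_{ji}D_i\Bigr),\qquad\Psi_j:=\sum_i\psi(a_{ji}).\]
The definition of $v(k)$ gives $A^{n-2}\ch_2(E)=-\frac12\sum_{i,j}r_jd_ia_{ji}$. Adding the inequalities of Lemma \ref{local}, we get
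\begin{equation}\label{sum}
0\leq\sum r_j\Psi_j\leq\sum A^{n-2}\ch_2(F(G_j)).
\end{equation}

\begin{lemma}\label{triv}
For small $\eta$, if $E$ is $H$-semistable and $v(E)=v(k)$, then $F(E)$ is trivial.
\end{lemma}

\begin{proof}
The Harder--Narasimhan filtration of $F(E)$ induces a filtration of $E$ by saturated subsheaves. Its factors $G_j$ have $F(G_j)$ semistable, and $\mu_1>\mu_2>\cdots$. Put $b_j=\sum_iw_i(a_{ji}-q_i)$. By semistability of $E$, the partial sums of the sequence $r_j(\mu_j-b_j)$ are non-positive, and the total sum is zero.

Let $J$ be the set of $j$ with $|\mu_j|\geq\mu_0$, and put $S=\sum_Jr_j\mu_j^2$. The sequence equal to $\mu_j$ on $J$ and to $0$ elsewhere is non-increasing. Summation by parts therefore gives $\sum_Jr_j\mu_j(\mu_j-b_j)\leq0$. By the Cauchy--Schwarz inequality,
\[S\leq\sum_Jr_jb_j^2.\]
For $0\leq q\leq1$ we have $(a-q)^2\leq a^2+(a-1)^2\leq1+4\psi(a)$. Hence $b_j^2\leq\eta^2(1+4\Psi_j)$.

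The factors outside $J$ have $A^{n-2}\ch_2(F(G_j))\leq0$, by Lemma \ref{cusp} and \eqref{bog}. So \eqref{sum} and \eqref{bog} give $\sum r_j\Psi_j\leq\frac12A^nS$. Since also $\sum_Jr_j\leq\mu_0^{-2}S$, we obtain
\[S\leq\eta^2(\mu_0^{-2}+2A^n)\,S.\]
For small $\eta$ this forces $J=\emptyset$. Now \eqref{sum} and Lemma \ref{cusp}(1) show that all $\mu_j$ vanish. Thus $F(E)$ is semistable of slope zero with $A^{n-2}\ch_2\geq0$, and Lemma \ref{cusp}(2) applies.
\end{proof}

\begin{lemma}\label{const}
If $v(E)=v(k)$ and $F(E)=V\otimes\cO_Y$, then $E^{\vee\vee}=E(V)$ for a configuration of type $k$ on $V$.
\end{lemma}

\begin{proof}
Let $r=\dim V$. Any complete flag in $V$ induces a filtration of $E$ with factors
\[\mathcal I_{W_l}\Bigl(-\sum_i a_{li}D_i\Bigr),\qquad l=1,\dots,r,\]
where $W_l$ has codimension at least two. By \eqref{sum}, all the integers $a_{li}$ are $0$ or $1$.

Put $n_{ij}=\sum_la_{li}a_{lj}$, so that $n_{ij}\leq\sum_la_{lj}=rq_j$. Comparing second Chern characters gives
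\[\sum_l[W_l]+\sum_{i\to j}(rq_j-n_{ij})D_iD_j=\sum_{\{i,j\}\text{ unjoined}}n_{ij}D_iD_j,\]
where $[W_l]$ is the codimension two cycle of $W_l$. Intersecting with $\Omega$, we find that for every flag:
\begin{itemize}
\item[(i)] each codimension two component of $W_l$ is of the form $D_i\cap D_j$;
\item[(ii)] if $i\to j$ and $a_{li}=0$, then $a_{lj}=0$.
\end{itemize}

Use the first and the last factor for all flags. This shows that $V\otimes\cO(-D_i)\subset E\subset V\otimes\cO$ at the generic point of $D_i$. So $E$ determines a rational map $\kappa:D_i\dashrightarrow\mathrm{Gr}(rk_i,V)$. Let $D^\circ$ be its domain of definition with the other $D_j$ removed. At $z\in D^\circ$, local sections of $E$ take values in $\kappa(z)$.

We claim that $\kappa$ is constant. Otherwise some $V'\subset V$ is complementary to $\kappa(z)$ for general $z\in D^\circ$ but not for all. The bad locus is a divisor in $D^\circ$; let $\zeta$ be one of its generic points. Take a flag containing $V'$, and let $E''$ be the image of $E$ in $(V/V')\otimes\cO$. By (i), $E''$ is free at $\zeta$. The inclusion $E''\subset(V/V')\otimes\cO$ is an isomorphism in codimension one near $\zeta$, hence at $\zeta$. But it is not surjective at $\zeta$, a contradiction.

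Let $K_i$ be the value of $\kappa$. For a flag starting with the line $\mathbb Cx$, we have $a_{1i}=0$ exactly when $x\in K_i$. So (ii) gives $K_i\subset K_j$ for $i\to j$. The sheaves $E$ and $E(V)$ agree in codimension one, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sheaves}]
The cokernel of the map defining $E(V)$ is supported on the $D_i\cap D_j$, with generic length $m_{ij}=\dim V/(K_i+K_j)$. With $r=\dim V$, we get
\[\ch_2(E(V))=\frac r2\sum q_iD_i^2+\sum_{\{i,j\}}m_{ij}D_iD_j.\]
If $i\to j$, then $m_{ij}=rq_j$. Choose a subsheaf $E\subset E(V)$ whose quotient is supported on the unjoined $D_i\cap D_j$, with generic lengths $m_{ij}$. Then $v(E)=v(k)$ and $E^{\vee\vee}=E(V)$.

Slope stability depends only on the reflexive hull. So the map is well defined by Lemma \ref{stab}, and it is surjective by Lemmas \ref{triv}, \ref{const} and \ref{stab}. An isomorphism $E(V)\cong E(V')$ induces an isomorphism of trivial bundles on $Y$. This is a linear map $V\cong V'$, and it preserves the subspaces $K_i$.
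\end{proof}

\section{Proofs of the main results}\label{s4}
Let $I$, $h$, $\Lambda$ and $k(t)$ be given by Theorem \ref{conf}. By Proposition \ref{sheaves}, Theorem \ref{main} follows, with $v_t=v(k(t))$, once we find a model with arbitrarily small weights $w$ proportional to $h$. We may first enlarge the pattern in ways that do not change the stable configurations.

\subsection{Threefold case}
\begin{proof}[Proof of Theorem \ref{main}(a)]
Write $I=\{1,\dots,s\}$. For each $j$, add an element $j'$ with an arrow $j'\to j$ and $k_{j'}=0$. The subspace $K_{j'}$ is zero, so its weight plays no role. Order the enlarged set so that the new elements come first.

Choose distinct points of $Y$, one for each arrow. Fix $m\gg0$. Let $Z_j$ be a general complete intersection of type $(m,mjh_j)$ through the points of the arrows at $j$. Let $Z_{j'}$ be one of type $(m,m)$ through the point of its arrow. These curves are smooth and irreducible. They meet only at the chosen points, with distinct tangents.

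Blow them up in order. If $i$ precedes $j$ and they are joined, then $D_i$ and $D_j$ meet transversally along a fibre of $D_j$, and
\[D_i^2D_j=0,\qquad D_iD_j^2=-1.\]
Unjoined divisors are disjoint, and no three divisors meet. So we have a model, with $\Omega$ any ample class. Two subspaces always admit a common adapted basis, so $E(V)$ is locally free. Moreover $v(E(V))=v(k)$.

Let $H=A-\varepsilon\sum c_iD_i$ with rational $c_i>0$. On the irreducible curves contracted by $\pi$, the divisor $-\sum c_iD_i$ has degree $c_i$, or $c_i-c_j$ where $i$ precedes $j$ and is joined to it. If these numbers are positive, then $H$ is ample for small $\varepsilon>0$.

For $j\in I$, take $c_j=1/j$. Then $c_jd_j=m^2A^3h_j$, and the intersection numbers above give
\[H^2D_j=2\varepsilon c_jd_j+\varepsilon^2(b_j-2c_jc_{j'}),\]
where the rational number $b_j$ does not depend on the $c_{i'}$. Put $c_{j'}=(b_j+\lambda h_j)/(2c_j)$, with $\lambda$ an integer so large that $c_{j'}>c_j$ for all $j$. Then
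\[H^2D_j=(2\varepsilon m^2A^3-\lambda\varepsilon^2)\,h_j\qquad(j\in I).\]
Hence $w$ is proportional to $h$ on $I$, and $\eta\to0$ as $\varepsilon\to0$. Take $\varepsilon$ small and rational, and clear denominators.
\end{proof}

\subsection{Fano case}
\begin{proof}[Proof of Theorem \ref{main}(b)]
Replace each $i$ by a chain of $h_i$ elements with the same $k_i$, and attach the old arrows to the first of them. The subspaces in a chain coincide, so we may assume that all weights are $1$.

Put $s=|I|$, $n=2s$ and $Z_i=\{x_{2i-1}=x_{2i}=0\}\subset\mathbf P^n$. The blow-up $X$ is a smooth toric subvariety of $\mathbf P^n\times(\mathbf P^1)^s$, and the $D_i$ are invariant divisors. The $i$-th factor $\mathbf P^1$ gives the nef class $L_i=A-D_i$. Since
\[-K_X=(s+1)A+\sum L_i,\]
the manifold $X$ is Fano. Put
\[\Omega=A^{n-2}+\sum_iL_iA^{n-3}+\sum_{i\to j}L_iL_jA^{n-4}.\]

Let $W\subset X$ be a subvariety of codimension two. Suppose $\pi(W)$ has codimension $c$ and lies in exactly $u$ of the $Z_i$. Then $2u\leq c\leq u+2$, which leaves three cases.
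\begin{itemize}
\item If $c=2$, then $A^{n-2}W>0$.
\item If $c=3$, then $u=1$ and $L_iA^{n-3}W>0$ for the corresponding $i$.
\item If $c=4$, then $W=D_i\cap D_j$ for some $i,j$. The general fibre of $W\to\pi(W)$ is the product of the $i$-th and $j$-th lines. So $\Omega W$ is $1$ if $i,j$ are joined, and $0$ otherwise.
\end{itemize}
Thus $X$ is a model. For small $\varepsilon>0$, the divisor $H=A-\varepsilon\sum D_i$ is ample. Its weights $w_i$ are equal by symmetry, and tend to zero with $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{re}]
Apply Theorem \ref{main} to the ring of Lemma \ref{dioph}. For the last assertion, take $T$ undecidable. The rank of $E_M$ is $N\prod|\nu_j|$, where $\nu$ is a zero of $f$ with $\nu_1/\nu_0=t$. A computable bound for the least rank would therefore decide membership in $T$ by a finite search.
\end{proof}

\subsection{Bridgeland case}
\begin{proof}[Proof of Theorem \ref{bri}]
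Let $C$ be the exceptional curve of $\mathbf F_1$ and $\ell$ the class of a line. The line bundles
\[(\mathcal L_0,\dots,\mathcal L_3)=(\cO,\cO(C),\cO(\ell),\cO(2\ell))\]
form a full strong exceptional collection. So do their exterior products $\mathcal L_\lambda$, $\lambda\in\{0,1,2,3\}^I$, on $X=(\mathbf F_1)^I$. By \cite{Bo}, the spaces $\Hom(\mathcal L_\lambda,-)$ identify a heart of $\mathrm D^b(X)$ with the finite-dimensional representations of a quiver with relations, whose arrows lower $\lambda$. For any linear form $\theta$, the central charge $Z=-\theta+\sqrt{-1}\dim$ defines a stability condition $\sigma$ with this heart.

Identify $\{0,1\}^I$ with the set of subsets of $I$. Since $\Hom(\mathcal L_0,\mathcal L_1)=\mathbb C$, the representations supported there are the commutative diagrams on this cube. Define $u_t$ and $\theta$ by
\[\begin{array}{c|ccc}
\text{vertex}&\emptyset&\{i\}&\{i,j\}\text{ for }i\to j\\\hline
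u_t&1&k_i(t)&k_i(t)\\
\theta&-s\Lambda&sh_i-o_i&1
\end{array}\]
where $s=|I|$ and $o_i<s$ is the number of arrows leaving $i$. Both are zero at the other vertices, except that $\theta$ is very large at $(3,\dots,3)$. Then $\theta(u_t)=0$.

A skyscraper sheaf has dimension one at each vertex. It is generated at $(3,\dots,3)$, because each $\mathcal L_3\otimes\mathcal L_j^{-1}$ is globally generated. Its proper subobjects miss this vertex, so it is stable. Hence $\sigma$ is geometric.

Take a stable representation with class in $\mathbb Q_{>0}u_t$, and let $V$ be its space at $\emptyset$. All maps to $V$ are injective, since a non-zero vector in a kernel would generate a subobject with $\theta>0$. Let $K_i\subset V$ be the space at $\{i\}$. For $i\to j$, the space at $\{i,j\}$ lies in $K_i\cap K_j$ and has the dimension of $K_i$. So $K_i\subset K_j$, and the representation is a configuration of type $k(t)$.

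For any such configuration and any $W\subset V$, there is a largest subobject with space $W$ at $\emptyset$. It has
\[\theta=s\Bigl(\sum h_i\dim(W\cap K_i)-\Lambda\dim W\Bigr),\]
and all other subobjects with this $W$ have smaller $\theta$. Hence $\sigma$-stability coincides with $h$-stability, and Theorem \ref{conf} completes the proof.
\end{proof}

\end{document}
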